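\documentclass[11pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbf X}
\newcommand{\bi}{\mathbf i}
\newcommand{\eps}{\varepsilon}
\newcommand{\smin}{\sigma_{\min}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{The sharp invertibility threshold for sparse random tensors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine when sparse simple random tensors are linearly independent. Let $\X$ be the $n^d\times m$ matrix whose columns are independent copies of $x^{(1)}\otimes\cdots\otimes x^{(d)}$. Here $d\ge2$ is fixed, and the coordinates of the factors are independent products of a Bernoulli$(p)$ selector and an $\alpha$-sub-exponential variable. For every $m\le n^d$ and $np\ge(\frac12+\eps)\log n$, the nonzero columns of $\X$ are linearly independent with high probability, and the constant $\frac12$ is best possible. As a consequence, the square matrix becomes invertible at $np=d\log n$, at the very moment when its last zero column disappears.

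For centered sub-Gaussian variables and $np\ge(1+\eps)d\log n$, we show that the smallest singular value of $\X$ equals $p^{d/2}(n^{d/2}-\sqrt{m-1})$ up to a factor $n^{o(1)}$, and up to a constant factor when $np\ge n^{c}$. Earlier bounds for this model required $np^d\gg1$ and excluded square matrices.
\end{abstract}

\section{Introduction}

A matrix with independent random entries usually has full rank. Koml\'os \cite{Kom} proved this for square matrices of zeros and ones. Rudelson and Vershynin \cite{RV08,RV09} found the quantitative form: an $N\times m$ matrix $A$, $m\le N$, with i.i.d.\ centered sub-Gaussian entries of variance one satisfies
\begin{equation}\label{eq:RV}
\smin(A)\gtrsim\sqrt N-\sqrt{m-1}
\end{equation}
with probability close to one. This theory has been extended to sparse matrices, and separately to matrices whose columns are tensor products. We study the model that has both features, and begin by recalling the two lines of work.

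For sparse matrices with independent entries, singularity has a simple cause. Costello and Vu \cite{CV} showed that for $np\ge(\frac12+\eps)\log n$ the rank of $G(n,p)$ is the number of non-isolated vertices. Addario-Berry and Eslava \cite{AE} proved hitting time theorems for invertibility. Basak and Rudelson \cite{BR17,BR21} bounded the smallest singular value of square sparse matrices down to the threshold $np=\log n$. Their bound has the expected order up to the factor $\exp(-C\log(1/p)/\log np)$.

Matrices whose columns are simple tensors $x^{(1)}\otimes\cdots\otimes x^{(d)}\in\R^{n^d}$ are called Khatri--Rao products. They occur in tensor decomposition \cite{BCMV,Anari}, data privacy \cite{Rud}, coding theory \cite{ASW} and the enumeration of polynomial threshold functions \cite{BV}. A column has $n^d$ entries but only $dn$ independent inputs, so much less is known. For dense sub-Gaussian factors and $m=(1-\theta)n^d$ columns, Vershynin \cite{Ver} proved $\smin\gtrsim\sqrt\theta$ and asked whether the order $\theta n^{d/2}$ suggested by \eqref{eq:RV} holds. Luh \cite{Luh} recently showed that tensor powers of dense random Boolean vectors stay linearly independent up to the dimension of their span.

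Sparse tensors were considered by Dai and Wang \cite{DW}, as the application of their concentration inequality for sparse polynomials; see \cite{DHWZ} for related embedding results. When each coordinate of each factor is kept with probability $p$, they proved, for $m\le(1-\theta)n^d$,
\begin{equation}\label{eq:DW}
\smin\gtrsim p^{d/2}\sqrt\theta\qquad\text{provided that}\qquad\theta\,np^d\gtrsim(\log n)^{2/\alpha}.
\end{equation}
The condition forces every factor to have more than $n^{1-1/d}$ nonzero coordinates on average, and it excludes square matrices. This leaves three questions. How sparse can the factors be? Can the number of columns reach the dimension? What is the order of the smallest singular value?

We answer the first two questions exactly, and the third up to a factor of the type found by Basak and Rudelson. Logarithmically many nonzero coordinates per factor suffice, even for square matrices, and zero columns are the only obstruction.

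\medskip
Section~\ref{sec:main} states the two main theorems and outlines their proofs. Section~\ref{sec:app} derives the critical window and a hitting time theorem. The proofs occupy Section~\ref{sec:proofs}, and two auxiliary estimates are proved in the appendix.

\section{Main results}\label{sec:main}

Fix $d\ge2$ and put $N=n^d$. Fix a real random variable $\xi$ with $\PP\{\xi=0\}=0$ which is $\alpha$-sub-exponential for some $0<\alpha\le2$, meaning that $\E\exp(c|\xi|^\alpha)<\infty$ for some $c>0$. (An atom at zero can be absorbed into the sparsity parameter.) The case $\alpha=2$ is the sub-Gaussian one. Let $p=p(n)\in(0,1]$. If $\xi$ is almost surely constant, we require $p\le\frac12$.

Let $x\in\R^n$ have coordinates $\delta_i\xi_i$, where $\delta_i\sim\mathrm{Bernoulli}(p)$, the $\xi_i$ are copies of $\xi$, and all these variables are independent. For independent copies $x_j^{(l)}$ of $x$, set
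\[
X_j=x_j^{(1)}\otimes\cdots\otimes x_j^{(d)},\qquad \X=(X_1,\dots,X_m)\in\R^{N\times m},\qquad m\le N.
\]
We call the $x_j^{(l)}$ the \emph{factors} of $X_j$, and the row indices $\bi\in[n]^d$ \emph{cells}.

We write $\|\cdot\|$ for the Euclidean and operator norms, and $\smin(\X)=\min_{\|a\|=1}\|\X a\|$. The vector $v_S$ agrees with $v$ on $S$ and vanishes elsewhere. Positive constants $C,c$ depend only on $d$, the law of $\xi$ and the parameter $\eps\in(0,\frac12]$ below, and may change between occurrences. We always assume that $n$ is large in terms of the same data.

Our first theorem needs no centering.

\begin{theorem}\label{thm:rank}
Let $m\le N$.
\begin{enumerate}
\item[(i)] If $np\ge(\frac12+\eps)\log n$, then with probability at least $1-(np)^{-1/3}$ the nonzero columns of $\X$ are linearly independent.
\item[(ii)] If $np\ge(1+\eps)d\log n$, then with probability at least $1-(np)^{-1/3}$ we have $\smin(\X)\ge n^{-C}$.
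\end{enumerate}
\end{theorem}

\paragraph{Random rectangles.} Take $d=2$ and $\xi=1$. The columns are then the indicator functions of combinatorial rectangles $S_j\times T_j\subseteq[n]^2$ whose sides are $p$-random sets. For $np=(2+\eps)\log n$ a typical rectangle has about $(2+\eps)^2\log^2n$ cells. Theorem~\ref{thm:rank} says that, with high probability, $n^2$ such rectangles form a basis of the space of $n\times n$ matrices.

\medskip
For centered variables we locate the smallest singular value from both sides.

\begin{theorem}\label{thm:smin}
Assume $\E\xi=0$, $\E\xi^2=1$ and $np\ge\max\{(1+\eps)d\log n,\,(\log n)^{2/\alpha}\}$. There is a constant $C$ such that, with
\[
\varrho=\exp\Big(-C\frac{\log n}{\log np}\Big),
\]
for all $1\le m\le N$ and $0<t<1$,
\[
\PP\bigg\{t\varrho\le\frac{\smin(\X)}{p^{d/2}\big(\sqrt N-\sqrt{m-1}\big)}\le\frac1{t\varrho}\bigg\}\ge1-Ct^{1/(2d+1)}-\frac C{\sqrt{np}}.
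\]
\end{theorem}

\subsection{Discussion of Theorems \ref{thm:rank} and \ref{thm:smin}}

The constant $d$ in Theorem~\ref{thm:rank}(ii) cannot be lowered, because for $m=N$ zero columns appear below $np=d\log n$. The constant $\frac12$ in (i) is also sharp. If $1\le np\le(\frac12-\eps)\log n$, a column has exactly one nonzero entry with probability $(np(1-p)^{n-1})^d\ge N^{-1/2+\eps/2}$. Among $N$ columns there are then far more than $\sqrt N$ of this kind. Their positions are independent and uniform, so two of them are proportional with high probability.

For sub-Gaussian $\xi$, Theorem~\ref{thm:smin} holds down to the threshold. We always have $\varrho=n^{-o(1)}$, and $\varrho$ is bounded below by a constant when $np\ge n^c$. The latter range contains the range of \eqref{eq:DW}. There, for $m=(1-\theta)N$, we obtain the exact order $\theta(np)^{d/2}$, which exceeds the bound in \eqref{eq:DW} by the factor $\sqrt{\theta N}$. The endpoint $p=1$ gives the order asked for in \cite{Ver}, for fixed $d$.

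We do not know whether $\varrho$ can be replaced by a constant for all $p$. Our failure probabilities are not optimal. The bound \eqref{eq:DW} holds with a much smaller one, and it does not need identically distributed variables.

We end with an outline of the proofs. As in \cite{RV08}, we show that vectors almost annihilated by $\X$ or $\X^\top$ are spread over many coordinates. As in \cite{BR17,BR21}, we pass through $O(\log n/\log np)$ scales and treat columns with unusually few entries separately. The estimates at a single scale must be rebuilt for tensors. For $\X^\top$, the cardinality of a set of cells is the wrong measure of its size: a column is likely to miss a whole slice. Lemma~\ref{lem:left} shows that covers by slices, fibers and cells give the right measure. For $\X$ the rows are dependent. Lemma~\ref{lem:right} obtains a small ball estimate by conditioning on all factors but one, as in \cite{Rud}, and then smoothing with a Gaussian. Finally, Theorem~\ref{thm:smin} follows from a self-improving bound on $\tr(\X^\top\X-\lambda)^{-1}$, the barrier potential of \cite{BSS,SV}. No information on the arithmetic structure of normal vectors is needed.

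\section{Applications: the critical window and the hitting time}\label{sec:app}

In this section $m=N$. Theorem~\ref{thm:rank}(i) reaches well below $np=d\log n$, so it describes the whole transition.

\begin{coro}\label{cor:window}
For every admissible sequence $p=p(n)$,
\[
\PP\{\X\text{ is invertible}\}=\big(1-(1-p)^n\big)^{dN}+o(1).
\]
In particular, if $np-d\log n\to w\in\R$, this probability tends to $\exp(-de^{-w})$.
\end{coro}

Next couple all values of $p$. Give each selector an independent label, uniform on $[0,1]$, and let the selector equal one when its label is at most $p$. This defines a process $\X(p)$. Let $p_*$ be the first time at which $\X(p)$ has no zero column.

\begin{coro}\label{cor:hit}
The matrix $\X(p_*)$ is invertible with probability $1-o(1)$.
\end{coro}

\paragraph{Remarks on the applications.} For $d=1$, zero rows and zero columns contribute equally to singularity. For $d\ge2$ the zero rows disappear much earlier, at $np\approx(d\log n)^{1/d}$, and play no role.

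In terms of interpolation, Corollary~\ref{cor:hit} says that a $d$-linear form on $\R^n$ can take arbitrary values at $n^d$ sparse random points, and is determined by them, as soon as no point has a zero factor. In the setting of Theorem~\ref{thm:smin}, Lemma~\ref{lem:norm} below shows that this problem has condition number at most $N^{1+o(1)}$ with high probability.

\section{Proofs of our main results}\label{sec:proofs}

Throughout this section
\[
k:=np\ge\tfrac12\log n,
\]
and $X$ denotes a generic column. The letters $\omega,\omega_i$ denote independent uniform signs. Besides Chernoff's bounds we use four known facts.
\begin{itemize}
\item[(F1)] \cite{Erd} If at least $\nu$ of the numbers $u_i$ satisfy $|u_i|\ge\tau$, then $\sum_iu_i\omega_i$ lies in any given interval of length $\tau$ with probability at most $C/\sqrt\nu$.
\item[(F2)] \cite[Chapter 9]{OD} A polynomial $W$ of degree at most $d$ in independent signs satisfies $\E W^4\le9^d(\E W^2)^2$.
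\item[(F3)] \cite{RV13} For a nonzero matrix $B\succeq0$, we have $\PP\{\sum_{i,j}B_{ij}\omega_i\omega_j\le\frac12\tr B\}\le2e^{-c\tr B/\|B\|}$.
\item[(F4)] \cite[Theorem 1.1]{Seg} If $A$ is an $n_1\times n_2$ matrix with i.i.d.\ centered entries and $1\le h\le2\log\max(n_1,n_2)$, then $\E\|A\|^h\le C^h(\E\max_i\|A_{i\cdot}\|^h+\E\max_j\|A_{\cdot j}\|^h)$.
\end{itemize}

We first isolate a symmetric part of the entries. Let $z,z'$ be independent copies of $\delta_1\xi_1$. For a small constant $c_0$, the event $\{c_0\le|z-z'|/2\le1/c_0\}$ has probability $\bar p\in[c_0p,2p]$. For $p\le\frac12$ this follows by letting exactly one of $z,z'$ vanish, and for $p>\frac12$ it holds because $\xi$ is not constant. Put $(b,\zeta)=(\frac{z+z'}2,\frac{z-z'}2)$ on this event and $(b,\zeta)=(z,0)$ off it. By exchangeability,
\begin{equation}\label{eq:rep}
z\overset{\mathrm{law}}=b+\omega\zeta,\qquad\PP\{\zeta\ne0\}=\bar p,\qquad c_0\le|\zeta|\le1/c_0\ \text{ whenever }\zeta\ne0.
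\end{equation}
We represent the coordinates of the factors in this way when convenient.

The next two lemmas are proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:norm}
With probability at least $1-1/n$ we have $\|\X\|\le Kk^{d/2}$, where $K=k^C$. If $\E\xi=0$ and $k\ge(\log n)^{2/\alpha}$, one can take $K=C$.
\end{lemma}

\begin{lemma}\label{lem:dist}
Let $Y$ be the tensor product of $d-1$ independent copies of $x$. There is a constant $c_1>0$ such that, for every subspace $V$ with $\dim V\le n^{d-1}/2$,
\[
\PP\{\dist(Y,V)<c_1k^{(d-1)/2}\}\le e^{-ck}.
\]
\end{lemma}

\subsection{Small ball estimates for a fixed vector}

For a family $\mathcal S$ of coordinate sets, put $\Delta(v,\mathcal S)=\min_{S\in\mathcal S}\|v_{S^c}\|$. When $\mathcal S$ consists of all sets of size at most $s$, where $s\ge0$ is real, we write $\Delta_s(v)$.

\begin{lemma}\label{lem:LO}
If $v\in\R^N$ and $\Delta_{\beta N}(v)\ge\rho>0$, then for all $t>0$,
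\[
\PP\{|\langle v,X\rangle|\le t^d\rho p^{d/2}\}\le C\beta^{-1/2}(t+k^{-1/2}).
\]
\end{lemma}

\begin{proof}
Suppose that a proportion at least $\beta$ of the entries of a tensor have modulus at least $\tau$. Then a proportion at least $\beta/2$ of its fibers in the last direction contain at least $\beta n/2$ such entries. Let $u$ be one of these fibers. Outside an event of probability $e^{-c\beta k}$, at least $c\beta k$ of the numbers $u_i\zeta_i$ have modulus at least $c_0\tau$. So \eqref{eq:rep} and (F1) give
\[
\PP\{|\langle u,x\rangle|\le t\tau\sqrt k\}\le C\beta^{-1/2}(t+k^{-1/2}).
\]
By Markov's inequality, outside an event of twice this probability, contraction with $x$ yields a tensor in which a proportion at least $\beta/4$ of the entries exceed $t\tau\sqrt k$ in modulus. The tensor $v$ satisfies our supposition with $\tau=\rho/\sqrt N$. Contracting $d$ times proves the lemma.
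\end{proof}

A \emph{flat} $F\subseteq[n]^d$ is a set obtained by fixing $\nu(F)\in\{0,\dots,d\}$ of the $d$ indices. Its \emph{cost} is $\bar p^{\,\nu(F)}$. Let $\mathcal F_q$ be the family of unions of flats of total cost at most $q$. For $q<\bar p^{\,d}$ it contains only the empty set. For $0<q\le\frac12$ we have
\begin{equation}\label{eq:flats}
\max_{S\in\mathcal F_q}|S|\le CNq/k,\qquad\log|\mathcal F_q|\le CNq/k.
\end{equation}
Indeed, a flat with $\nu(F)\ge1$ has at most $N\bar p^{\,\nu(F)}/(n\bar p)$ cells. Also, a union involves at most $q/\bar p^{\,d}$ of the $(n+1)^d$ flats, so $\log|\mathcal F_q|\le CNq(\log n)/k^d$. This is at most $CNq/k$ because $d\ge2$.

\begin{lemma}\label{lem:left}
There is a constant $\kappa>0$ such that for $N/3\le m\le N$, $0<q\le\frac12$ and $v\in\R^N$,
\[
\PP\{\|\X^\top v\|<\kappa k^{d/2}\Delta(v,\mathcal F_q)\}\le e^{-cNq}.
\]
\end{lemma}

\begin{proof}
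Normalize so that $\bar p^{\,d}\Delta(v,\mathcal F_q)^2=q$. By Chernoff's bound it suffices to show that $\E\min(1,\langle v,X\rangle^2)\ge cq$.

Let $\chi_\bi$ be the indicator that $\zeta^{(l)}_{i_l}\ne0$ for all $l\le d$, and put $Z=\sum_\bi v_\bi^2\chi_\bi$. Given the variables $b$ and $\zeta$, the quantity $\langle v,X\rangle$ is a polynomial of degree at most $d$ in the signs. Its terms of degree $d$ show that its second moment is at least $c_0^{2d}Z$. By (F2) and the Paley--Zygmund inequality,
\[
\E\min(1,\langle v,X\rangle^2)\ge c\,\E\min(1,Z).
\]

We now truncate $Z$ along flats, in the spirit of the moment theory of $U$-statistics \cite{GLZ}. Choose $(w_\bi)$ maximizing $\mu:=\bar p^{\,d}\sum_\bi w_\bi$ subject to
\[
0\le w_\bi\le v_\bi^2,\qquad\bar p^{\,d-\nu(F)}\sum_{\bi\in F}w_\bi\le1\quad\text{for every flat }F.
\]
Let $Z'=\sum_\bi w_\bi\chi_\bi\le Z$, so that $\E Z'=\mu$. Each cell lies in $2^d$ flats, so the constraints give $\E[Z'\mid\chi_\bi=1]\le2^d$. Hence $\E Z'^2\le2^d\mu$. Since $y-y^2/4\le\min(1,y)$, taking $y=2^{-d}Z'$ gives $\E\min(1,Z)\ge\frac34 2^{-d}\mu$.

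Let $S$ be the union of the flats whose constraint holds with equality. Such a flat costs $\bar p^{\,d}\sum_{\bi\in F}w_\bi$, so their total cost is at most $2^d\mu$. By maximality, $w_\bi=v_\bi^2$ outside $S$. Thus either $2^d\mu>q$, or $S\in\mathcal F_q$ and $\mu\ge\bar p^{\,d}\|v_{S^c}\|^2\ge q$. In both cases $\mu\ge2^{-d}q$.
\end{proof}

\begin{lemma}\label{lem:right}
There is a constant $\kappa>0$ such that for $0<s\le N/k$, $a\in\R^m$ and every set $U$ of at most $N/8$ cells,
\[
\PP\{\|(\X a)_{U^c}\|<\kappa k^{d/2}\Delta_s(a)\}\le2e^{-csk}.
\]
\end{lemma}

\begin{proof}
Normalize so that $\Delta_s(a)^2=s$. Either more than $s$ coordinates of $a$ exceed $1$ in modulus, or the other coordinates have squared norm at least $s$. So we can choose $0\le\theta_j\le\min(1,a_j^2)$ with $\sum_j\theta_j=s$. Write $X_j=x_j\otimes Y_j$ and $\lambda=k^{-(d-1)/2}$. By Markov's inequality it suffices to prove
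\begin{equation}\label{eq:laplace}
I:=\E\exp\big(-\tfrac12\lambda^2\|(\X a)_{U^c}\|^2\big)\le2e^{-csk}.
\end{equation}

\emph{Step 1: Gaussian smoothing.} For $i\in[n]$, let $V_{i,0}\subseteq\R^{n^{d-1}}$ be the coordinate subspace given by the cells of $U$ with first index $i$. Let the $g_i$ be independent standard Gaussian vectors in $V_{i,0}^\perp$. Put $\psi(y)=\E[\sin^2(y\zeta)\mid\zeta\ne0]$. By \eqref{eq:rep}, $|\E e^{\mathrm iyz}|\le\E|\cos y\zeta|\le e^{-\bar p\psi(y)/2}$. Averaging over the $x_j$ first, we get
\[
I=\E\exp\Big(\mathrm i\lambda\sum_{i,j}a_jx_j(i)\langle g_i,Y_j\rangle\Big)\le\E\exp\Big(-\sum_{i,j}\frac{\bar p\theta_j}2f_{ij}\Big),
\]
where $f_{ij}=\min\{1,\psi(\lambda a_j\langle g_i,Y_j\rangle)/\theta_j\}$ and indices with $\theta_j=0$ are dropped. Let $\chi_{ij}\sim\mathrm{Bernoulli}(\bar p\theta_j/2)$ be new independent variables. Jensen's inequality gives $I\le\E\exp(-\sum_{i,j}\chi_{ij}f_{ij})$.

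For $j=1,2,\dots$, \emph{accept} the pair $(i,j)$ if $\chi_{ij}=1$ and $\lambda\dist(Y_j,V_{i,j-1})\ge c_1$. In that case let $V_{i,j}$ be the span of $V_{i,j-1}$ and $Y_j$, and otherwise let $V_{i,j}=V_{i,j-1}$. Let $Q$ be the total number of accepted pairs.

Condition on all $Y_j$ and $\chi_{ij}$, and reveal the values $\langle g_i,Y_j\rangle$ for the accepted pairs in order. Given the earlier values, $\lambda\langle g_i,Y_j\rangle$ is Gaussian with standard deviation at least $c_1$. So for fixed $\zeta\ne0$, the variable $y=\lambda a_j\langle g_i,Y_j\rangle\zeta$ is Gaussian with standard deviation $\sigma\ge c_0c_1\sqrt{\theta_j}$. Whatever its mean, $\PP\{\dist(y,\pi\mathbb Z)\le u\}\le Cu(1+1/\sigma)$. Hence $\sin^2y\ge c\theta_j$ with probability at least $\frac12$. By concavity of $\min(1,\cdot)$, the conditional mean of $f_{ij}\in[0,1]$ is at least $c$. It follows that
\begin{equation}\label{eq:IQ}
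I\le\E e^{-cQ}.
\end{equation}

\emph{Step 2: many pairs are accepted.} Now reveal $Y_j$ and $(\chi_{ij})_i$ for $j=1,2,\dots$ in turn. Suppose that at most $N/8$ pairs were accepted before step $j$. Then $\sum_i\dim V_{i,j-1}\le N/4$, so at least half of these subspaces have dimension at most $n^{d-1}/2$. Let $Z_j$ be the number of $i$ with $\lambda\dist(Y_j,V_{i,j-1})\ge c_1$. By Lemma~\ref{lem:dist} and Markov's inequality, $Z_j\ge n/4$ with conditional probability at least $1-2e^{-ck}$. The number $Q_j$ of pairs accepted at step $j$ therefore satisfies, conditionally on the past,
\[
\E e^{-Q_j}\le\E e^{-\bar p\theta_jZ_j/4}\le\big(\E e^{-\bar pZ_j/4}\big)^{\theta_j}\le e^{-ck\theta_j}.
\]
Iterating gives $\E[e^{-Q}\mathbf 1_{\{Q\le N/8\}}]\le e^{-csk}$. Since $sk\le N$, we get $\PP\{Q\le c'sk\}\le e^{-csk/2}$ with $c'=\min(\frac18,\frac c2)$. Together with \eqref{eq:IQ}, this proves \eqref{eq:laplace}.
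\end{proof}

\subsection{Approximate null vectors are spread}

Call a column \emph{regular} if each of its factors has at least $\eta k$ coordinates of modulus at least $\eta$. We fix $\eta\in(0,\frac14]$ so small that $\PP\{|\xi|\ge\eta\}\ge1-\eps/8$ and, by Chernoff's bound,
\begin{equation}\label{eq:irr}
\PP\{X\text{ is irregular}\}\le de^{-(1-\eps/4)k}\le de^{-3k/4}.
\end{equation}
Let $\mathcal R$ and $\mathcal I$ be the sets of indices of regular and irregular columns. Outside an event of probability $n^{-2}+de^{-k/4}$,
\begin{equation}\label{eq:typ}
|\mathcal I|\le Ne^{-k/2},\quad\text{and every factor has at most $k^2$ nonzero coordinates.}
\end{equation}

Fix a constant $\kappa\le\eta^{3d/2}/2$ that works in Lemmas~\ref{lem:left} and \ref{lem:right}. Take $K\ge1$ from Lemma~\ref{lem:norm}, and set
\begin{equation}\label{eq:par}
L=\frac{12K}\kappa,\qquad\beta=\frac{c_2}{\log^2L},\qquad\rho=L^{-(2d+3)\log n/\log k}.
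\end{equation}
The constant $c_2$ is small, so that $\beta\log(e/\beta)\log L$ is as small as we need. Note that $\log L\le C\log k$. A unit vector $v$ is \emph{spread} if $\Delta_{\beta N}(v)\ge\rho$.

We use the following net argument for both $\X$ and $\X^\top$. Let $\{\emptyset\}=\mathcal S_0\subseteq\cdots\subseteq\mathcal S_J$ be families of coordinate sets. Suppose that numbers $h_1,\dots,h_J$ satisfy
\[
h_{\ell+1}\ge2h_\ell,\qquad\log|\mathcal S_\ell|\le h_\ell,\qquad\max_{S\in\mathcal S_\ell}|S|\le h_\ell.
\]
Write $D_\ell(v)=\Delta(v,\mathcal S_\ell)$. We say that $v$ has \emph{type} $\ell<J$ if $\ell$ is the first index with $D_{\ell+1}(v)<D_\ell(v)/L$. A vector of type $\ell$ has $D_\ell(v)\ge L^{-\ell}\|v\|$, and a vector with no type has $D_J(v)\ge L^{-J}\|v\|$.

\begin{lemma}\label{lem:net}
Fix $\ell<J$ and $E\ge48h_{\ell+1}\log L$. Let $M$ be a random matrix such that $\PP\{\|Mu\|<\kappa k^{d/2}D_\ell(u)\}\le e^{-E}$ for every fixed $u$. Then, outside an event of probability $e^{-E/2}$, the bound $\|M\|\le Kk^{d/2}$ implies
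\begin{equation}\label{eq:type}
\|Mv\|\ge\tfrac12\kappa k^{d/2}D_\ell(v)\qquad\text{for all $v$ of type $\ell$.}
\end{equation}
\end{lemma}

\begin{proof}
Let $v$ have type $\ell$ and $D_\ell(v)=1$, and let $S_i\in\mathcal S_i$ attain $D_i(v)$. The vector $v$ is within $1/L$ of $\sum_{i=1}^{\ell+1}(v_{S_i}-v_{S_{i-1}})$. The $i$th term has norm at most $2D_{i-1}(v)\le2L^{\ell+1-i}$. It is supported on one of at most $e^{2h_i}$ sets of size at most $2h_i$. By the volumetric bound, it can be approximated within $L^{-(\ell+2-i)}$ by a point of a fixed set of cardinality at most $L^{6(\ell+2-i)h_i}$.

Summing over $i$, we obtain a fixed set of cardinality at most $L^{24h_{\ell+1}}\le e^{E/2}$ that contains a point $u$ with $\|u-v\|\le3/L$. Take a union bound over this set. As $D_\ell$ is $1$-Lipschitz and $L\ge12$,
\[
\|Mv\|\ge\kappa k^{d/2}(1-3/L)-3Kk^{d/2}/L\ge\tfrac12\kappa k^{d/2}.\qedhere
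\]
\end{proof}

In both applications, $\mathcal S_J$ is the family of sets of size at most $\beta N$, with $h_J=\beta N\log(e/\beta)$, and $J\le(2d+2)\log n/\log k$. Then $\rho<\frac12\kappa L^{-J}$. So if \eqref{eq:type} holds for all $\ell<J$, a unit vector with $\|Mv\|\le\rho k^{d/2}$ has no type, and is therefore spread.

\begin{prop}\label{prop:left}
Let $N/3\le m\le N$. With probability at least $1-2/k$, every unit vector $v\in\R^N$ with $\|\X^\top v\|\le\rho k^{d/2}$ is spread.
\end{prop}

\begin{proof}
Put $q_\ell=\frac12k^{-(J-1-\ell)/2}$ for $0\le\ell<J$, where $J\ge1$ is the least integer for which $q_0<\bar p^{\,d}$. Then $J$ obeys the required bound, and $Nq_0\ge ck^{3/2}$. For $\ell<J$ take $\mathcal S_\ell=\mathcal F_{q_\ell}$ and $h_\ell=CNq_\ell/k$, as \eqref{eq:flats} permits. Since $\beta\ge c/\log^2k$, we have $\mathcal S_{J-1}\subseteq\mathcal S_J$ and $h_J\ge2h_{J-1}$.

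Lemma~\ref{lem:left} supplies the hypothesis of Lemma~\ref{lem:net} for $M=\X^\top$ with $E=cNq_\ell$. For $\ell\le J-2$ we have $h_{\ell+1}\log L\le CNq_\ell k^{-1/2}\log k=o(E)$. For $\ell=J-1$ we have $E=cN/2$, and $E\ge48h_J\log L$ by the choice of $c_2$. The total failure probability is at most $1/n+\sum_\ell e^{-cNq_\ell/2}\le2/k$.
\end{proof}

\begin{prop}\label{prop:right}
Let $m\le N$. With probability at least $1-2/k$, the vector $a_{\mathcal R}$ is spread for every $a\in\R^m$ with $\|a_{\mathcal R}\|=1$ and $\|\X a\|\le\rho k^{d/2}$.
\end{prop}

\begin{proof}
Let $U$ be the union of the supports of the irregular columns. Under \eqref{eq:typ},
\begin{equation}\label{eq:U}
|U|\le Ne^{-k/2}k^{2d}\le Nn^{-1/8}.
\end{equation}
Condition on $\mathcal I$ and on the irregular columns, and assume \eqref{eq:U}. Let $M$ be the submatrix of $\X$ with rows outside $U$ and columns in $\mathcal R$. Then $\|\X a\|\ge\|Ma_{\mathcal R}\|$ and $\|M\|\le\|\X\|$.

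Put $s_\ell=(N/k)k^{-(J-1-\ell)/2}$ for $0\le\ell<J$, where $J$ is the least integer for which $s_0<1$. Put $s_J=\beta N$. Then $J$ obeys the required bound, $s_0\ge k^{-1/2}$ and $s_1\ge1$. Let $\mathcal S_\ell$ consist of the subsets of $\mathcal R$ of size at most $s_\ell$, and let $h_\ell=s_\ell\log(eN/s_\ell)$. We show that \eqref{eq:type} holds at level $\ell$ outside an event of probability $e^{-cs_\ell k}$, given the bound on $\|\X\|$ and \eqref{eq:typ}. These probabilities sum to at most $e^{-c\sqrt k}$, so this proves the proposition.

\emph{Large scales: $s_{\ell+1}\ge Nk^{-4d}$.} By \eqref{eq:irr}, the joint law of the regular columns has density at most $(1-de^{-3k/4})^{-N}\le\exp(Ne^{-k/2})$ with respect to the law of unconditioned columns. Since $Ne^{-k/2}=o(s_\ell k)$, Lemma~\ref{lem:right} supplies the hypothesis of Lemma~\ref{lem:net} with $E=cs_\ell k$. For $\ell\le J-2$ we have $h_{\ell+1}\log L\le Cs_\ell\sqrt k\log^2k=o(E)$. For $\ell=J-1$ we have $E=cN$, and we use the choice of $c_2$.

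\emph{Small scales: $s_{\ell+1}<Nk^{-4d}$.} Write $s=s_\ell$, $s'=s_{\ell+1}=s\sqrt k$ and $\Lambda=\log(N/s')$, so that $4d\log k\le\Lambda\le d\log n$. The \emph{core} of a regular column is the box $\prod_l\{i:|x^{(l)}_j(i)|\ge\eta\}$. Given $T\in\mathcal S_{\ell+1}$, call $j\in T$ \emph{crowded} if more than half of its core is covered by $U$ and the supports of the other columns in $T$. We claim that, outside an event of probability $e^{-csk}$, no $T$ has more than $s$ crowded elements.

Assume the claim. Let $v$ have type $\ell$ and $D_\ell(v)=1$, and let $T$ attain $D_{\ell+1}(v)$. The restriction of $v$ to the uncrowded elements of $T$ has norm at least $1-1/L$. Each uncrowded column has at least $(\eta k)^d/2$ cells outside $U$ that it shares with no other column of $T$, and its entries there have modulus at least $\eta^d$. Hence $\|Mv_T\|\ge\kappa k^{d/2}(1-1/L)$. As $\|Mv_{T^c}\|\le Kk^{d/2}/L$, we obtain \eqref{eq:type}.

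To prove the claim, condition also on the multiset of coordinates of each factor, and assume \eqref{eq:typ}. The factors of the regular columns are now independent uniform rearrangements of given vectors. The set $U$ together with the supports of any $s'$ columns has density at most
\[
n^{-1/8}+k^{2d}e^{-\Lambda}\le u:=2e^{-\Lambda/(8d)}.
\]
Fix a set $W$ of cells of density at most $u$, and let $\phi$ be the proportion of the core of one regular column that lies in $W$. We bound $\phi$ by Hoeffding's averaging device \cite{Hoe}. Put $h=\lceil\eta k\rceil\le n/2$. Choose a uniform sequence of $h$ distinct points in each side of the core, and combine these sequences into cells $\bi_1,\dots,\bi_h$. Given the core, the number $H$ of these cells in $W$ has mean $h\phi$. Without conditioning on the core, each cell lies in $W$ with probability at most $2^du$ given the earlier cells. By Jensen's inequality, $\E u^{-h\phi}\le\E u^{-H}\le(1+2^d)^h$. Therefore
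\begin{equation}\label{eq:core}
\PP\{\phi\ge\tfrac14\}\le\big((1+2^d)u^{1/4}\big)^h\le e^{-c\Lambda k}.
\end{equation}

Suppose that $T$ has more than $s$ crowded elements. Order $T$ increasingly or decreasingly. For one of these two orders, there is a set $T'\subseteq T$ of more than $s/2$ columns, each having a quarter of its core covered by $U$ and the preceding columns of $T$. There are at most $e^{Cs'\Lambda}$ choices of $T$, $T'$ and the order. Exposing the columns in that order and using \eqref{eq:core}, we bound the probability by $\exp(Cs'\Lambda-c\Lambda ks/2)\le e^{-csk}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rank}}

Both statements pass to subsets of the columns, so let $m=N$. Take $K=k^C$ in \eqref{eq:par}. Then $\rho\ge n^{-C}$ and $\beta\ge c/\log^2k$.

\emph{Step 1: reduction to irregular columns.} We follow the distance argument of \cite{RV08}. Let $H_j$ be the span of the columns other than $X_j$, and let $B=\{j:\dist(X_j,H_j)\le\rho/\sqrt N\}$. Choose a unit vector orthogonal to $H_j$ as a function of those columns. By Proposition~\ref{prop:left} it is spread with probability at least $1-2/k$. Lemma~\ref{lem:LO} with $t=k^{-1/2}$ then gives $\PP\{j\in B\}\le C(\beta k)^{-1/2}$. So $|B|\le\beta N$ outside an event of probability $Ck^{-1/2}\log^3k$.

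Assume this and the conclusion of Proposition~\ref{prop:right}. If $\|a_{\mathcal R}\|=1$ and $\|\X a\|\le\rho k^{d/2}$, then $a_{\mathcal R}$ is spread, so $|a_j|\ge\rho/\sqrt N$ for some $j\notin B$. Then $\|\X a\|\ge|a_j|\dist(X_j,H_j)\ge\rho^2/N$. Thus, with probability at least $1-Ck^{-1/2}\log^3k$,
\begin{equation}\label{eq:key}
\|\X a\|\ge n^{-C}\|a_{\mathcal R}\|\qquad\text{for all }a\in\R^N.
\end{equation}
By \eqref{eq:irr},
\begin{equation}\label{eq:noirr}
\PP\{\mathcal I\ne\emptyset\}\le de^{-\eps k/4}\qquad\text{if }k\ge(1+\eps)d\log n.
\end{equation}
This proves (ii). By \eqref{eq:key}, every linear dependency involves only irregular columns. For (i) it remains to show that, when $k\le2d\log n$, the nonzero irregular columns are independent with probability at least $1-n^{-c}$.

\emph{Step 2: no large dependent set.} Consider a minimal dependent set of $t\ge2$ nonzero irregular columns. Join two of them if their supports meet. By minimality this graph is connected, and every cell in one of the supports lies in a second one.

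Condition on the multiset of coordinates of each factor, and assume \eqref{eq:typ}. The support of a column meets a fixed box with sides of size at most $k^2$ with probability at most $k^{4d}/N$. Counting spanning trees, the expected number of connected sets of $4d+1$ irregular columns is at most
\[
C(Nn^{-1/4})^{4d+1}(k^{4d}/N)^{4d}=n^{-1/4+o(1)}.
\]
So we may assume $t\le4d$.

\emph{Step 3: no small dependent set.} We now use no conditioning. Fix $t$ columns, $2\le t\le4d$, and fix $l\le d$. Let $S_1,\dots,S_t\subseteq[n]$ be the supports of their $l$th factors, and put $u=|\bigcup_jS_j|$ and $w=\sum_j|S_j|$. If the columns form a minimal dependent set, then every point of the union lies in two of the sets. Moreover, the incidence graph of the sets and their points is connected, so $w\ge u+t-1$.

The probability that these properties hold with $u>t$ is at most $(nt^2p^2)^{t+1}=n^{-t-1+o(1)}$. The probability that they hold with $u\le t$ is at most
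\[
C\max_{u,w}n^up^w(1-p)^{tn-w}\le n^{-(t-1)+o(1)}e^{-tk}\le n^{-t-2\eps+o(1)},
\]
where we used $k\ge(\frac12+\eps)\log n$ and $t\ge2$. The events for the $d$ values of $l$ are independent. Hence the expected number of minimal dependent sets of $t$ nonzero columns is at most $N^tn^{-d(t+2\eps)+o(1)}=n^{-2d\eps+o(1)}$. This proves (i).\qed

\subsection{Proof of Theorem \ref{thm:smin}}

Now $K$, $L$ and $\beta$ are constants, and $\rho=\exp(-C\log n/\log k)$. Assume first that $m\ge N/2$, and put
\[
r=N-m+1,\qquad\gamma=\tfrac12t^{2d}\rho^2.
\]
Let $G=\X^\top\X$, with eigenvalues $\lambda_1\le\cdots\le\lambda_m$. Let $\X_{-j}$ be $\X$ without its $j$th column, and put $G_j=\X_{-j}^\top\X_{-j}$. Let $P_j$ be the orthogonal projection onto $\ker\X_{-j}^\top$. Its rank is at least $r$, with equality if $G_j$ is invertible. Let $\mu_i$ be the nonzero eigenvalues of $\X_{-j}\X_{-j}^\top$, with orthonormal eigenvectors $u_i$; we suppress their dependence on $j$. Define
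\[
\Phi(\lambda)=\tr(G-\lambda)^{-1},\qquad\Phi_j(\lambda)=\tr(G_j-\lambda)^{-1},\qquad T_j(\lambda)=\sum_i\frac{\langle u_i,X_j\rangle^2}{\mu_i-\lambda}.
\]
For $0\le\lambda<\lambda_1$, Schur's complement formula and eigenvalue interlacing give
\begin{gather}
\big((G-\lambda)^{-1}\big)_{jj}=\frac1{\|P_jX_j\|^2-\lambda(1+T_j(\lambda))},\label{eq:schur}\\
\Phi(\lambda)-\frac1{\lambda_1-\lambda}\le\Phi_j(\lambda)\le\Phi(\lambda).\label{eq:inter}
\end{gather}

We need two facts about the column $X_j$. First, $\E X_jX_j^\top=p^dI$. So if $G_j$ is invertible, the conditional means of $\|P_jX_j\|^2$ and $T_j(\lambda)$ given $\X_{-j}$ are $p^dr$ and $p^d\Phi_j(\lambda)$. Second, let weights $w_i\ge0$ and unit vectors $v_i$ with $\|\X_{-j}^\top v_i\|\le\rho k^{d/2}$ be functions of $\X_{-j}$. By Proposition~\ref{prop:left}, Lemma~\ref{lem:LO} and Markov's inequality,
\begin{equation}\label{eq:weighted}
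\PP\Big\{\sum_iw_i\langle v_i,X_j\rangle^2<\gamma p^d\sum_iw_i\Big\}\le C(t+k^{-1/2}).
\end{equation}

\emph{The lower bound.} Put
\[
D=\gamma p^dr,\qquad\Psi=\frac{8N}{\rho^2D},\qquad\lambda_*=\frac{tD}{4p^d\Psi}=\frac{t^{4d+1}\rho^6}{128}\cdot\frac{p^dr^2}N.
\]
Call $j$ \emph{good} if $\|P_jX_j\|^2\ge D$, and if $T_j(\lambda)\le p^d\Psi/t$ for every $\lambda\ge0$ below the spectrum of $G_j$ with $\Phi_j(\lambda)\le\Psi$. The first condition fails with probability at most $C(t+k^{-1/2})$, by \eqref{eq:weighted} for $r$ orthonormal vectors in $\ker\X_{-j}^\top$. The values of $\lambda$ in the second condition form a closed interval, possibly empty, determined by $\X_{-j}$. Since $T_j$ is increasing, Markov's inequality at its right endpoint shows that this condition fails with probability at most $t$.

Now use Markov's inequality, \eqref{eq:noirr} and Proposition~\ref{prop:right}. Outside an event of probability $C(t+k^{-1/2})$, at most $\beta N$ indices are bad, and every unit eigenvector of $G$ with eigenvalue at most $\rho^2k^d$ is spread. Such an eigenvector has squared norm at least $\rho^2$ on the good indices. In particular $G$ is invertible, because $X_j\notin H_j$ for good $j$.

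Let $0\le\lambda<\lambda_1$ with $\lambda\le\lambda_*$, and suppose that
\begin{equation}\label{eq:diag}
\big((G-\lambda)^{-1}\big)_{jj}\le2/D\qquad\text{for all good }j.
\end{equation}
Summing over good $j$ gives $\rho^2\sum_{\lambda_i\le\rho^2k^d}(\lambda_i-\lambda)^{-1}\le2N/D$. Since $\lambda_*\le\rho^2k^d/2$ and $D\le k^d$, the other eigenvalues contribute at most $2N/(\rho^2D)$ to $\Phi(\lambda)$. So \eqref{eq:diag} implies $\Phi(\lambda)\le\Psi/2$.

By \eqref{eq:schur}, \eqref{eq:diag} holds at $\lambda=0$. It also holds whenever $\lambda\le\lambda_*$ and $\Phi(\lambda)\le\Psi$. Indeed, then $\Phi_j(\lambda)\le\Psi$ by \eqref{eq:inter}, and since $p^d\Psi\ge1$, every good $j$ has
\[
\lambda(1+T_j(\lambda))\le2\lambda_*p^d\Psi/t=D/2.
\]
The continuous function $\Phi$ starts below $\Psi$ and tends to infinity as $\lambda\uparrow\lambda_1$. We have shown that it cannot take the value $\Psi$ at any $\lambda\le\lambda_*$. Therefore $\lambda_1>\lambda_*$.

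\emph{The upper bound.} Call $j$ \emph{typical} if $G_j$ is singular, or if
\[
\|P_jX_j\|^2\le p^dr/t\qquad\text{and}\qquad1+T_j(0)\ge\gamma p^d\Phi_j(0).
\]
Apply \eqref{eq:weighted} to the $u_i$ with $\mu_i\le\rho^2k^d$, with weights $1/\mu_i$. The other eigenvalues contribute at most $N/(\rho^2k^d)\le1/(\gamma p^d)$ to $\Phi_j(0)$. Together with Markov's inequality for $\|P_jX_j\|^2$, this shows that $j$ is typical with probability at least $1-C(t+k^{-1/2})$. So outside an event of probability $C(t+k^{-1/2})$, at least $N/4$ indices are typical.

We may assume $\lambda_1>0$. Then \eqref{eq:schur} gives $\Phi(0)\ge tN/(4p^dr)$. If $\Phi(0)\le2/\lambda_1$, it follows that $\lambda_1\le8p^dr/(tN)$. Otherwise $\Phi_j(0)\ge\Phi(0)/2$ for all $j$, by \eqref{eq:inter}. Differentiating \eqref{eq:schur} at $\lambda=0$, we get
\[
\frac{\Phi(0)}{\lambda_1}\ge\tr G^{-2}=\sum_j\frac{1+T_j(0)}{\|P_jX_j\|^4}\ge\frac N4\cdot\frac{t^2}{p^{2d}r^2}\cdot\frac{\gamma p^d\Phi(0)}2.
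\]
In both cases $\lambda_1\le8p^dr^2/(t^2\gamma N)$.

\emph{Conclusion.} With probability at least $1-C(t+k^{-1/2})$ we have shown that
\[
ct^{2d+1}\rho^3\le\frac{\smin(\X)}{p^{d/2}r/\sqrt N}\le\frac C{t^{d+1}\rho}.
\]
The quantity $r/\sqrt N$ is within a factor $2$ of $\sqrt N-\sqrt{m-1}$. Renaming $t^{2d+1}$ as $t$ proves the theorem for $m\ge N/2$.

For $m<N/2$, the quantity $p^{d/2}(\sqrt N-\sqrt{m-1})$ is comparable to $k^{d/2}$. The lower bound follows by adding columns, which can only decrease $\smin$. The upper bound follows from $\smin(\X)\le\|X_1\|$ and $\E\|X_1\|^2=k^d$.\qed

\subsection{Proofs of Corollaries \ref{cor:window} and \ref{cor:hit}}

\begin{proof}[Proof of Corollary \ref{cor:window}]
The probability that no column vanishes is $(1-(1-p)^n)^{dN}$. For $np\le\frac34\log n$ this is $o(1)$. For larger $p$, apply Theorem~\ref{thm:rank}(i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hit}]
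Fix $w>0$ and let $W=\{p:|np-d\log n|\le w\}$. Then $\PP\{p_*\in W\}$ converges to $\exp(-de^{-w})-\exp(-de^w)$, which tends to $1$ as $w\to\infty$.

Let $\mathcal D(p)$ be the event that the nonzero columns of $\X(p)$ are dependent. Let $Z(p)$ be the number of factors with exactly one nonzero coordinate at time $p$. At time $p_*$ some selector switches on and is the only active one in its factor. Conditioning on the label of a selector and summing over all selectors, we get
\[
\PP\{p_*\in W,\ \mathcal D(p_*)\}\le\int_W\E\big[Z(p)\mathbf 1_{\mathcal D(p)}\big]\,\frac{dp}p.
\]
On $W$, the variable $Z(p)$ is binomial with mean $O_w(\log n)$, while $\int_Wdp/p=O_w(1/\log n)$. By the Cauchy--Schwarz inequality and Theorem~\ref{thm:rank}(i), the integral is $O_w((\log n)^{-1/6})$.
\end{proof}

\appendix
\section{Supplementary proofs of Lemmas \ref{lem:norm} and \ref{lem:dist}}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:norm}]
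With probability at least $1-1/n$, every row and column of $\X$ has at most $k^{2d}$ nonzero entries, and all entries have modulus at most $(C\log n)^{d/\alpha}$. The Schur test then gives the first assertion.

Now let $\E\xi=0$ and $q=\lfloor\log n\rfloor$. The matrix $\X$ is linear in the array $(x_j^{(l)})_j$ for each $l$. By Jensen's inequality, $\E\|\X\|^{2q}$ does not decrease if we give the coordinates of the factors the symmetric law of $z-z'$. We do so, and compare with the $n\times2n$ matrix $A$ with i.i.d.\ entries of this law.

The expansion of the trace factors over the $d$ directions, as for random product states \cite{AHH}. For a partition $\pi$ of $\mathbb Z/q\mathbb Z$, attach independent columns $y_B$ of the law of $Ae_1$ to its blocks $B$. Put $\mathsf M(\pi)=\E\prod_i\langle y_{B(i)},y_{B(i+1)}\rangle$, where $B(i)$ is the block containing $i$. By symmetry, $\mathsf M(\pi)\ge0$. The falling factorials satisfy $(m)_j\le n^{dj}\le((2n)_j)^d$ for $j\le q$. Therefore
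\[
\E\tr(\X^\top\X)^q=\sum_\pi(m)_{|\pi|}\mathsf M(\pi)^d\le\Big(\sum_\pi(2n)_{|\pi|}\mathsf M(\pi)\Big)^d=\big(\E\tr(A^\top A)^q\big)^d.
\]

For integers $s\ge1$ we have $\E|z-z'|^{2s}\le pC^s(s!)^{2/\alpha}$. Let $y$ be a row or column of $A$. Expand $\|y\|^{2q}$ according to the number $j$ of distinct coordinates that occur, and use $s!\le q^{s-1}$ for $s\le q$. This gives
\[
\E\|y\|^{2q}\le C^q\sum_{j=1}^q(2k)^j\,\frac{q!}{j!}\,q^{(q-j)(2/\alpha-1)}\le C^q(k+q^{2/\alpha})^q\le(Ck)^q.
\]
By (F4), $\E\tr(A^\top A)^q\le3n^2(Ck)^q\le(C'k)^q$. Hence $\E\|\X\|^{2q}\le(C'k)^{dq}$, and Markov's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:dist}]
Put $e=d-1$, and let $P$ be the orthogonal projection onto $V^\perp$. Represent the factors by \eqref{eq:rep}. Resample the signs of one factor. If both resulting copies of $PY$ have norm at most $\tau$, then so does half their difference. Applying this and Jensen's inequality to each factor in turn, we get
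\[
\PP\{\|PY\|\le\tau\}^{2^e}\le\PP\{\|P(y_1\otimes\cdots\otimes y_e)\|\le\tau\}.
\]
Here the $y_l$ are independent, with i.i.d.\ coordinates $\frac12(\omega-\omega')\zeta$. These coordinates are symmetric and bounded, and their variance $\sigma^2$ is comparable to $p$. Outside an event of probability $e^{-ck}$, all $y_l$ satisfy $\|y_l\|^2\le Ck$.

We expose the factors one at a time, as in \cite{Ver}. Let $f_l$ be the conditional expectation of $\|P(y_1\otimes\cdots\otimes y_e)\|^2$ given $y_1,\dots,y_l$. Then $f_0=\sigma^{2e}\tr P\ge ck^e$. Also $f_l=\langle B_ly_l,y_l\rangle$, where $B_l\succeq0$ depends only on $y_1,\dots,y_{l-1}$ and satisfies
\[
\sigma^2\tr B_l=f_{l-1},\qquad\|B_l\|\le(n\sigma^2)^{e-l}\prod_{l'<l}\|y_{l'}\|^2.
\]
Suppose that $f_{l-1}\ge ck^e$ and $\|B_l\|\le Ck^{e-1}$. By Chernoff's bound, $\sum_i(B_l)_{ii}y_l(i)^2\ge f_{l-1}/2$ with probability at least $1-e^{-c'k}$. Given the moduli $|y_l(i)|$, the variable $f_l$ is a quadratic form in independent signs. Its matrix is positive semidefinite, has this sum as its trace, and has norm at most $Ck^{e-1}$. By (F3), $f_l\ge f_{l-1}/4$ with probability at least $1-3e^{-c'k}$. After $e$ steps we obtain $f_e\ge4^{-e}f_0$ outside an event of probability $Ce^{-ck}$, which proves the lemma.
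\end{proof}

\end{document}
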